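\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}{\lVert\cdot\rVert}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Rectifiability of uniform measures\\ for all $C^2$ norms and for $\ell^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
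\textsc{Abstract.} Suppose that, around almost every point, a measure in $\R^n$ gives to all small balls a mass exactly proportional to $r^\alpha$. We prove that the measure is rectifiable, in every dimension and codimension, if the balls are those of a $C^2$ norm or of the $\ell^1$ norm. No curvature, strict convexity or analyticity is assumed. The first step of the proof works for every norm and shows that $\alpha$ is an integer.

\medskip
\textsc{Keywords:} uniform measure, density, rectifiability, norm, tangent measure, stress tensor.

\medskip
\textsc{MSC (2020):} 28A75 (primary); 49Q15, 46B20, 52A40 (secondary).
\end{quote}

\section{Introduction}

Fix a norm $\norm$ on $\R^n$, with closed balls $B(x,r)$. A Radon measure $\mu$ has \emph{$\alpha$-density} if
\begin{equation}\label{eq:density}
0<\lim_{r\to0}\frac{\mu(B(x,r))}{r^\alpha}<\infty\qquad\text{for $\mu$-almost every $x$.}
\end{equation}
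For the Euclidean norm and $\mu\ne0$, Marstrand \cite{Mar} proved that $\alpha$ is then an integer $m$. Preiss \cite{Pre} proved that $\mu$ is \emph{$m$-rectifiable}: it is absolutely continuous with respect to $\HH^m$ and is carried by countably many Lipschitz images of $\R^m$. See \cite{DL} for an exposition.

Both proofs use the scalar product, and less is known for other norms. Integrality was proved by Lorent \cite{L07} for polytopes when $\alpha\le2$, and by Del Nin and Merlo \cite{DM} for every norm in the plane. Rectifiability was studied by Wilson \cite{Wil} for sets of Hausdorff density one in strictly convex spaces, and by Bate \cite{B25} for one-dimensional measures in metric spaces.

For general measures of higher dimension, the rectifiability problem already presents itself when the ratio in \eqref{eq:density} is constant. This case cannot be avoided, since the blow-ups of a measure with density are of this kind. For the Euclidean norm, Kirchheim and Preiss \cite{KP} showed that the supports of these \emph{uniform measures} are real analytic varieties. Their method extends to polynomial norms, see also \cite{CT}. Without analyticity, the one result we know is a long paper of Lorent \cite{L03}, who proved that locally $2$-uniform measures for the cube in $\R^3$ are rectifiable.

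Here we prove a theorem of Lorent's type in all dimensions and codimensions. Call a norm \emph{admissible} if
\begin{equation}\label{eq:admissible}
\|z\|=N(z)+\sum_{j}|\ell_j(z)|,
\end{equation}
where $N$ is either zero or a norm of class $C^2$ away from the origin, and $\{\ell_j\}$ is a finite, possibly empty, family of non-zero linear forms. Every $C^2$ norm is admissible, even if its sphere has flat pieces. So is the norm of every subspace of $\ell^1_k$.

We say that $\mu$ has \emph{finite rank} if $\mu$-almost all of $\R^n$ is covered by countably many Borel sets $E$ with this property: for some $r_0>0$, the functions
\[
(0,r_0]\ni r\mapsto\mu(B(x,r)),\qquad x\in E,
\]
span a finite-dimensional space. This holds if, for almost every $x$, the ratio in \eqref{eq:density} is constant for small $r$, or is a polynomial in $r$ for small $r$. It also holds if $\mu$ is uniformly distributed, that is, if $\mu(B(x,r))$ is independent of $x\in\supp\mu$.

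\begin{theorem}\label{thm:main}
Let $\norm$ be an admissible norm on $\R^n$, and let $\mu\neq0$ be a Radon measure of finite rank with $\alpha$-density. Then $\alpha$ is an integer $m$, and $\mu$ is $m$-rectifiable. In particular, every uniform or locally uniform measure is rectifiable.
\end{theorem}

Thus, for an admissible norm, all the blow-ups at almost every point of an arbitrary measure with density are rectifiable. The first step of the proof does not use \eqref{eq:admissible}. We record its outcome, which removes the restriction $n=2$ from the theorem of \cite{DM}.

\begin{theorem}\label{thm:marstrand}
Let $\norm$ be any norm on $\R^n$, and let $\mu\ne0$ have $\alpha$-density. Then $\alpha$ is an integer, and $\mu$ has a flat tangent measure at almost every point.
\end{theorem}

\subsection{The classical strategy}
If $\mu$ is uniform, then every radial potential
\[
F(x)=\int\varphi(\|z-x\|)\,d\mu(z)
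\]
is constant on $\supp\mu$. In \cite{KP} the potentials are analytic, and their level sets cut out the support. In \cite{Mar,Pre,KoP} they are expanded to first and second order, which gives information on barycenters and second moments.

Del Nin and Merlo observed that the first order expansion makes sense for any norm, if the barycenter is formed with the gradient of the norm. We take this idea from them. They combine it with a touching point argument that is specific to the plane.

\subsection{The updated strategy}
Let $W$ be the linear span of all directions tangent to $\mu$ at a typical point. Three steps replace the touching point argument.

\medskip
\textit{Stress tensor.} The barycenters of a tangent measure $\nu$ vanish on $W$. We read this as the equilibrium of a system of particles with antisymmetric pair forces. The associated stress tensor, as in Irving and Kirkwood \cite{IK}, is a matrix field $T$ with $\operatorname{div}(T\nu)=0$ and $\tr T=\alpha$. We show that $T^2=T$, so that $\alpha$ is an integer. The principle that a divergence constraint makes blow-ups translation invariant is borrowed from the theory of varifolds \cite{All,AS,DDG}.

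\medskip
\textit{Second order argument.} We expand $F$ between two points of $\mu$ whose distance tends to zero, while the radius of the kernel stays fixed. This bounds from above the contribution of the Hessian of the norm, in every tangent direction. At a scale where $\mu$ is close to a plane $V$, Brunn's theorem on parallel sections gives the opposite bound. Equality forces $T$ to have operator norm at most one.

For the terms $|\ell_j|$ the Hessian is carried by hyperplanes. Its contribution depends on slices of $\mu$, which are not continuous under weak convergence. We show that on average it can only drop in the limit, by an energy increment argument of the kind used in Szemer\'edi's regularity lemma.

\medskip
\textit{Monotonicity.} The bound $\|T\|\le1$ is what the proof of the monotonicity formula for minimal surfaces needs; compare \cite{Pham} for a related sign condition. A uniform measure is in the equality case, and we deduce that $\supp\nu$ is isometric to a normed space. Bate's criterion \cite{B22} then gives rectifiability.

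\subsection{Remarks}
Theorem \ref{thm:main} falls short of Preiss's theorem for admissible norms. Finite rank is used to compare centers at arbitrarily small distance with a fixed radius, and \eqref{eq:density} alone does not allow this.

The theorem also does not cover the cube when $n\ge3$, so it does not contain Lorent's result. The creases of the maximum norm are only parts of hyperplanes, and Section \ref{sec:second} needs to control entire slices.

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects notation and known results. Section \ref{sec:bary} treats barycenters and the stress tensor for an arbitrary norm. Section \ref{sec:second} contains the second order argument, and Section \ref{sec:mono} the monotonicity argument. The two theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

A measure with $0$-density is purely atomic, and then both theorems are trivial. From now on $\alpha>0$. We fix the functions
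\[
\varphi(t)=(1-t)_+^3,\qquad \psi(t)=-\varphi'(t)=3(1-t)_+^2\qquad(t\ge0).
\]
Note that $\psi$ is non-increasing, that $\psi\ge3/4$ on $[0,1/2]$, and that $\varphi''$ is non-negative and Lipschitz.

\subsection{Norms}
A vector $\xi$ belongs to the subdifferential $\partial\|z\|$ exactly when
\begin{equation}\label{eq:subdiff}
\xi\cdot z=\|z\|\qquad\text{and}\qquad \xi\cdot y\le\|y\|\quad\text{for all }y\in\R^n.
\end{equation}
We fix an odd, Borel, positively $0$-homogeneous selection $u(z)\in\partial\|z\|$, and set
\[
\Delta(z,h):=\|z-h\|-\|z\|+u(z)\cdot h\in[0,2\|h\|].
\]
For a general norm we take the subgradient of least Euclidean length. For an admissible norm we take $u(z)=\nabla N(z)+\sum_j\sgn(\ell_j(z))\nabla\ell_j$, with $\sgn0=0$ and $u(0)=0$. In that case
\begin{equation}\label{eq:split}
\Delta(z,h)=\Delta_N(z,h)+\sum_j\beta(\ell_j(z),\ell_j(h)),\qquad \beta(a,b):=|a-b|-|a|+b\sgn a,
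\end{equation}
where $\Delta_N$ is the corresponding remainder of $N$. We have $0\le\Delta_N(z,h)\le C\|h\|^2/\|z\|$ and $\beta(a,0)=0$. Moreover,
\begin{equation}\label{eq:beta}
\beta(a,b)=2\int_0^{|b|}\mathbf 1_{\{0<a\sgn b<s\}}\,ds\quad(a\ne0),\qquad\int_\R\beta(a,b)\,da=b^2.
\end{equation}

\begin{remark}\label{rmk:weak}
Let $\gamma_i\rightharpoonup\gamma$ be Radon measures on a Euclidean space, let $y$ be a continuous map into $\R^n$, and let $\xi_i\in\partial\|y\|$ hold $\gamma_i$-almost everywhere. Then, along a subsequence, $\xi_i\gamma_i\rightharpoonup\xi\gamma$ with $\xi\in\partial\|y\|$ $\gamma$-almost everywhere. Indeed, the $\xi_i$ are bounded, and both conditions in \eqref{eq:subdiff} pass to weak limits.
\end{remark}

\subsection{Tangent and uniform measures}
Put $\mu_{x,r}(A):=r^{-\alpha}\mu(x+rA)$. The set $\Tan(\mu,x)$ consists of the weak limits of $\mu_{x,r_i}$ with $r_i\to0$.

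A measure $\nu$ is \emph{$\alpha$-uniform} if $0\in\supp\nu$ and, for some $\Theta>0$, $\nu(B(x,r))=\Theta r^\alpha$ for all $x\in\supp\nu$ and $r>0$. We speak of a \emph{locally uniform} measure when this identity is required only for small $r$. A measure is \emph{flat} if it is a Haar measure on a linear subspace. For an $\alpha$-uniform $\nu$ and $x\in\supp\nu$, integration in the radius gives
\begin{equation}\label{eq:radial}
\int\varphi\Big(\frac{\|z-x\|}r\Big)d\nu(z)=c\,r^\alpha,\qquad
\int\psi\Big(\frac{\|z-x\|}r\Big)\frac{\|z-x\|}{r}\,d\nu(z)=\alpha\,c\,r^\alpha,
\end{equation}
with $c=c(\alpha,\Theta)>0$. The tangent measures of $\nu$ at points of its support are $\alpha$-uniform with the same $\Theta$.

The following facts are standard; see \cite[Section 2.3]{DM} and \cite[Chapter 14]{Mat}.

\begin{proposition}\label{prop:tan}
Let $\mu$ have $\alpha$-density. For $\mu$-almost every $x$ the following hold.
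\begin{itemize}
\item[(i)] Every sequence $\mu_{x,r_i}$ with $r_i\to0$ has a convergent subsequence, and every $\nu\in\Tan(\mu,x)$ is $\alpha$-uniform.
\item[(ii)] If $\nu\in\Tan(\mu,x)$, $z\in\supp\nu$ and $r>0$, then $\nu_{z,r}\in\Tan(\mu,x)$. Consequently $\Tan(\nu,z)\subseteq\Tan(\mu,x)$.
\end{itemize}
\end{proposition}

\begin{definition}[Regular pieces]
Let $\mu$ have $\alpha$-density. A compact set $E$ is a \emph{regular piece} if there are $r_0\in(0,1]$ and $C$ such that
\begin{equation}\label{eq:regular}
C^{-1}r^\alpha\le\mu(B(x,r))\le Cr^\alpha\qquad(x\in E,\ 0<r\le r_0),
\end{equation}
and the functions $\mu(B(x,\cdot))$, $x\in E$, span a finite-dimensional space on $(0,r_0]$. For $x\in E$, let $D(x)$ be the set of all limits of $(y_k-x)/s_k$ with $y_k\in E$ and $s_k\downarrow0$. Let $W(x)$ be the linear span of $D(x)$.
\end{definition}

If $\mu$ has finite rank, then countably many regular pieces cover almost all of $\R^n$. When working with one piece, we restrict $\mu$ to a large open ball. We may therefore assume that $\mu$ is finite and compactly supported.

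\begin{lemma}\label{lem:cone}
Let $E$ be a regular piece. For $\mu$-almost every $x\in E$ the following hold.
\begin{itemize}
\item[(i)] If $\mu_{x,r_i}\rightharpoonup\nu$ and $R>0$, then the points of $B(0,R)\cap(E-x)/r_i$ are uniformly within distance $o(1)$ of $\supp\nu$.
\item[(ii)] $D(x)$ is the union of the supports of the measures in $\Tan(\mu,x)$, and $D(x)=-D(x)$.
\item[(iii)] For every $w\in D(x)$ and $\eta>0$, the set $\{y\in E:D(y)\cap B(w,\eta)\ne\emptyset\}$ has $\mu$-density one at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The lower bound in \eqref{eq:regular} gives (i). It also shows that each point of $D(x)$ lies in the support of a tangent measure. The converse holds at density points of $E$, where $\mu$ and $\mu\res E$ have the same blow-ups. If $w\in\supp\nu$, then $-w\in\supp\nu_{w,1}$, so Proposition \ref{prop:tan}(ii) gives the symmetry.

For a closed ball $U$, the set $\{y\in E:D(y)\cap U\ne\emptyset\}$ is a $G_\delta$. The density theorem, applied to the balls with rational center and radius, gives (iii).
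\end{proof}

\subsection{Slices}
Let $\mu$ be finite and compactly supported, and let $\ell\ne0$ be a linear form. Disintegrate $\mu=\int\sigma_t\,d(\ell_\#\mu)(t)$, with $\sigma_t$ a probability measure on $\{\ell=t\}$. Let $p(t)$ be the derivative of the distribution function of $\ell_\#\mu$.

By de la Vall\'ee Poussin's theorem \cite[Chapter IV]{Saks}, $p(t)$ exists in $(0,\infty]$ at $\ell_\#\mu$-almost every $t$ that is not an atom, and $\ell_\#\mu$ equals $p\,dt$ on $\{p<\infty\}$. We call $\tau_t:=p(t)\sigma_t$ the \emph{slice} of $\mu$ at level $t$; it may be infinite. Thus
\begin{equation}\label{eq:coarea}
\mu\res G=\int\tau_t\res G\,dt\qquad\text{for every Borel set $G$ on which $p\circ\ell$ is finite.}
\end{equation}

\begin{lemma}\label{lem:slices}
For $\mu$-almost every $x$ such that $t=\ell(x)$ is not an atom of $\ell_\#\mu$, the following hold.
\begin{itemize}
\item[(i)] The function $I(b):=\int\beta(\ell(z-x),b)\,d\mu(z)$ satisfies $I(b)/b^2\to p(t)$ as $b\to0$.
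\item[(ii)] The probability measures $I(b)^{-1}\beta(\ell(\cdot-x),b)\,\mu$ converge weakly to $\sigma_t$ as $b\to0$.
\item[(iii)] $\sigma_t(B(x,r))/\mu(B(x,r))\to\infty$ as $r\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:beta}, for $b>0$ we have
\[
\beta(\ell(\cdot-x),b)\,\mu=2\int_0^b\mu\res\{t<\ell<t+s\}\,ds,
\]
and symmetrically for $b<0$. This gives (i). On the line, the differentiation theorem holds with one-sided intervals for every Radon measure. Applying it to $t\mapsto\int g\,d\sigma_t$, for $g$ in a countable dense set of continuous functions, we get (ii). Finally, $\sigma_t$ is singular to $\mu$ when $t$ is not an atom, so (iii) holds at $\sigma_t$-almost every point.
\end{proof}

\subsection{Two known theorems}
The first is the stability of the Brunn--Minkowski inequality, in the case of equal volumes.

\begin{theorem}[Figalli, Maggi, Pratelli \cite{FMP}]\label{thm:FMP}
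If $K,L\subset\R^m$ are convex bodies with $|K|=|L|$, then
\[
\Big(\min_{x\in\R^m}\frac{|K\triangle(x+L)|}{|K|}\Big)^2\le C(m)\Big(\frac{|\frac12(K+L)|^{1/m}}{|K|^{1/m}}-1\Big).
\]
\end{theorem}

The second is the case of subsets of $\R^n$ in Bate's characterization of rectifiable metric spaces.

\begin{theorem}[Bate {\cite[Theorem 1.2]{B22}}]\label{thm:bate}
Let $E\subset\R^n$ be compact, with $\HH^m(E)<\infty$. Suppose that for $\HH^m$-almost every $x\in E$ the lower $m$-density of $E$ at $x$ is positive, and there is $K_x$ such that the support of every tangent measure of $\HH^m\res E$ at $x$ is $K_x$-bi-Lipschitz homeomorphic to $\R^m$. Then $E$ is $m$-rectifiable.
\end{theorem}

\section{Barycenters}\label{sec:bary}

In this section the norm is arbitrary, $\mu$ has $\alpha$-density, and $E$ is a regular piece. We define the \emph{potential} and the \emph{barycenter}
\[
F_r(x):=\int\varphi\Big(\frac{\|z-x\|}r\Big)d\mu(z),\qquad
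b_r(x):=\frac1r\int\psi\Big(\frac{\|z-x\|}r\Big)u(z-x)\,d\mu(z).
\]
The latter is a weighted form of the non-linear barycenter of \cite{DM}. Taylor's formula for $\varphi$ gives, for fixed $x$ and $r$,
\begin{equation}\label{eq:taylor}
F_r(x+h)-F_r(x)=b_r(x)\cdot h-P_r(x,h)+Q_r(x,h)+O(\|h\|^3),
\end{equation}
where the two non-negative terms $P_r$ and $Q_r$ are
\begin{align*}
P_r(x,h)&:=\frac1r\int\psi\Big(\frac{\|z-x\|}r\Big)\Delta(z-x,h)\,d\mu(z),\\
Q_r(x,h)&:=\frac1{2r^2}\int\varphi''\Big(\frac{\|z-x\|}r\Big)\big(\|z-x-h\|-\|z-x\|\big)^2d\mu(z).
\end{align*}
Formula \eqref{eq:taylor} holds for every Radon measure. For $x\in E$ and $r\le r_0$ we have
\[
F_r(x)\le Cr^\alpha,\qquad |b_r(x)|\le Cr^{\alpha-1},\qquad Q_r(x,h)\le Cr^{\alpha-2}\|h\|^2.
\]
Since $F_r(x)=\int_0^1\psi(t)\mu(B(x,rt))\,dt$, the restrictions $F_r|_E$ with $0<r\le r_0$ span a finite-dimensional space $\mathcal F$ of Lipschitz functions on $E$.

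\subsection{Vanishing barycenters}

\begin{lemma}[Decay of barycenters]\label{lem:decay}
There is $C$ such that $|b_r(x)\cdot w|\le Cr^\alpha\|w\|$ for $\mu$-almost every $x\in E$, all $w\in D(x)$ and all $r\le r_0$.
\end{lemma}

\begin{proof}
On $\mathcal F$ the Lipschitz constant is bounded by a multiple of the supremum norm. Hence $F_r|_E$ is $Cr^\alpha$-Lipschitz. For $x+h\in E$, formula \eqref{eq:taylor} and $P_r\ge0$ give
\[
b_r(x)\cdot h\ge-Cr^\alpha\|h\|-O(\|h\|^2).
\]
Therefore $b_r(x)\cdot w\ge-Cr^\alpha\|w\|$ for $w\in D(x)$. By Lemma \ref{lem:cone}(ii) the same holds for $-w$.
\end{proof}

\begin{definition}[Balanced measures]
An $\alpha$-uniform measure $\nu$ supported in a linear subspace $W$ is \emph{balanced in $W$} if there is a Borel map $\bar u$ with the following properties. For $\nu\times\nu$-almost every $(x,z)$,
\[
\bar u(x,z)\in\partial\|z-x\|\qquad\text{and}\qquad\bar u(z,x)=-\bar u(x,z).
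\]
For every $\rho>0$ and $w\in W$,
\begin{equation}\label{eq:balance}
\int\psi\Big(\frac{\|z-x\|}\rho\Big)\,\bar u(x,z)\cdot w\,d\nu(z)=0\qquad\text{for $\nu$-almost every $x$.}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:balanced}
For $\mu$-almost every $x_0\in E$, every $\nu\in\Tan(\mu,x_0)$ is balanced in $W(x_0)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cone}(ii), $\nu$ is supported in $W(x_0)$. Let $\mu_i=\mu_{x_0,r_i}\rightharpoonup\nu$. By Remark \ref{rmk:weak} we may assume that $u(z-x)\,(\mu_i\times\mu_i)\rightharpoonup\bar u\,(\nu\times\nu)$, with $\bar u(x,z)\in\partial\|z-x\|$. Since $u$ is odd, $\bar u$ is antisymmetric.

By linearity it suffices to check \eqref{eq:balance} for $w\in D(x_0)$. The functions
\[
v_i(x):=\int\psi\Big(\frac{\|z-x\|}\rho\Big)u(z-x)\cdot w\,d\mu_i(z)=\rho\,r_i^{1-\alpha}\,b_{\rho r_i}(x_0+r_ix)\cdot w
\]
are locally bounded, uniformly in $i$. Fix $\eta\in(0,1)$. For $\mu_i$-almost every $x$ such that $x_0+r_ix\in E$ and $D(x_0+r_ix)$ meets $B(w,\eta)$, Lemma \ref{lem:decay} gives $|v_i(x)|\le C(\rho,w)(r_i+\eta)$. By Lemma \ref{lem:cone}(iii), the other points of a bounded set have $\mu_i$-measure $o(1)$.

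As $\eta$ is arbitrary, $\int gv_i\,d\mu_i\to0$ for every $g\in C_c(\R^n)$. This is \eqref{eq:balance}.
\end{proof}

\subsection{The stress tensor}

\begin{definition}[Cylindrical planes]\label{def:cyl}
A subspace $V\subseteq W$ is \emph{cylindrical in $W$} if for every $w\in W$ there is $\bar w\in V$ such that
\begin{equation}\label{eq:cyl}
\xi\cdot w=\xi\cdot \bar w\qquad\text{for almost every $v\in V$ and every $\xi\in\partial\|v\|$.}
\end{equation}
\end{definition}

In that case $\|\bar w\|\le\|w\|$. Indeed, $\|w\|\ge\xi\cdot\bar w\ge\|v\|-\|v-\bar w\|$, and we may let $v\to\bar w$.

\begin{proposition}\label{prop:stress}
Let $\nu$ be $\alpha$-uniform and balanced in $W$. Then $\alpha$ is an integer $m$, and there is a Borel field of linear maps $T(z):W\to W$ with the following properties.
\begin{itemize}
\item[(i)] $\int\nabla g(z)\cdot T(z)w\,d\nu(z)=0$ for all $w\in W$ and $g\in C_c^\infty(\R^n)$.
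\item[(ii)] For $\nu$-almost every $z$, the map $T(z)$ is a projection onto an $m$-plane $V(z)$, with operator norm $\|T(z)\|\le m$. Every measure in $\Tan(\nu,z)$ is flat, with support $V(z)$.
\item[(iii)] If $V(z)$ is cylindrical in $W$ for $\nu$-almost every $z$, then $\|T(z)\|\le1$ for $\nu$-almost every $z$.
\end{itemize}
\end{proposition}

\begin{proof}
With $c$ as in \eqref{eq:radial}, define
\[
T_\rho(x)w:=\frac1{c\rho^{\alpha+1}}\int\psi\Big(\frac{\|z-x\|}\rho\Big)\big(\bar u(x,z)\cdot w\big)(z-x)\,d\nu(z),\qquad w\in W.
\]
By \eqref{eq:subdiff} and \eqref{eq:radial}, $\tr T_\rho=\alpha$ and $\|T_\rho\|\le\alpha$ almost everywhere. Let $T$ be a weak-$*$ limit in $L^\infty(\nu)$ of $T_{\rho_k}$, for some $\rho_k\to0$. Then $\tr T=\alpha$ and $\|T\|\le\alpha$.

Multiply \eqref{eq:balance} by $g(x)$ and integrate. By antisymmetry,
\[
\iint\psi\Big(\frac{\|z-x\|}\rho\Big)\big(\bar u(x,z)\cdot w\big)\big(g(z)-g(x)\big)\,d\nu(z)\,d\nu(x)=0.
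\]
Expanding $g$ at $x$ gives $\int\nabla g\cdot T_\rho w\,d\nu=O(\rho)$, which proves (i).

Let $z$ be a Lebesgue point of $T$ at which $\bar u(z,\cdot)\in\partial\|\cdot-z\|$ holds $\nu$-almost everywhere. Let $V(z)$ be the range of $T(z)$. By Remark \ref{rmk:weak}, every sequence $\rho\to0$ has a subsequence along which $\nu_{z,\rho}\rightharpoonup\lambda$ and
\begin{equation}\label{eq:Tlimit}
T_\rho(z)w\to\frac1c\int\psi(\|y\|)\,(\xi(y)\cdot w)\,y\,d\lambda(y),\qquad \xi(y)\in\partial\|y\|.
\end{equation}
Blowing up (i), we obtain $\int\nabla g\cdot T(z)w\,d\lambda=0$ for all $g$ and $w$. Thus $\lambda$ is invariant under translations by $V(z)$.

Take $v\in V(z)$. On each line parallel to $v$, the number $\xi(y)\cdot v$ is the derivative of the norm along $v$ wherever this derivative exists, hence almost everywhere. Integrating by parts on these lines,
\begin{equation}\label{eq:parts}
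\int\psi(\|y\|)(\xi(y)\cdot v)\,y\,d\lambda=-\int\partial_v\big[\varphi(\|y\|)\big]\,y\,d\lambda=v\int\varphi(\|y\|)\,d\lambda=c\,v.
\end{equation}
The limit does not depend on the subsequence, so $T_\rho(z)T(z)\to T(z)$ boundedly, for almost every $z$. On the other hand, $T_{\rho_k}T$ converges weakly-$*$ to $T^2$. Hence $T^2=T$, and $\alpha=\tr T(z)=\dim V(z)$ is an integer $m$.

We next show that $\lambda$ is flat. It is the product of Lebesgue measure on $V(z)$ and a measure $\kappa$ on a complement. Let $a(y)$ be the volume of $B(0,1)\cap(y+V(z))$. Uniformity says that $\int a(y/r)\,d\kappa(y)=\Theta$ for all $r$. Letting $r\to0$ gives $a(0)\kappa(\{0\})=\Theta$. Letting $r\to\infty$, Fatou's lemma shows that the total mass of $\kappa$ is at most $\Theta/a(0)$. So $\kappa$ is a point mass at $0$, and (ii) is proved.

Finally, suppose that $V(z)$ is cylindrical. By \eqref{eq:cyl}, \eqref{eq:Tlimit} and \eqref{eq:parts}, $T_\rho(z)w\to\bar w$, where $\|\bar w\|\le\|w\|$. A bounded almost everywhere limit agrees with the weak-$*$ limit, so (iii) follows.
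\end{proof}

\section{Second order argument}\label{sec:second}

In this section and the next, the norm is admissible and $E$ is a regular piece of positive measure. By Section \ref{sec:bary}, $\alpha=m\ge1$ is an integer. We also assume that
\begin{equation}\label{eq:dichotomy}
\text{for each $j$, either $\ell_j$ is constant on $E$, or $\ell_j(E)$ contains no atom of $(\ell_j)_\#\mu$.}
\end{equation}
Let $J$ be the set of indices satisfying the second alternative. For $j\notin J$, the form $\ell_j$ vanishes on $E-E$ and on every $D(x)$. For $j\in J$ we write $\sigma^j_x$ and $\tau^j_x$ for the conditional measure and the slice of $\mu$ on $\{\ell_j=\ell_j(x)\}$.

\subsection{A pointwise inequality}
For $w\in D(x)$ define
\begin{align*}
S_j(x,r)&:=r^{1-m}\int\psi\Big(\frac{\|z-x\|}r\Big)d\tau^j_x(z),\\
H_r(x,w)&:=r^{1-m}\int\psi\Big(\frac{\|z-x\|}r\Big)\nabla^2N(z-x)[w,w]\,d\mu(z)+2\sum_{j:\,\ell_j(w)\ne0}\ell_j(w)^2S_j(x,r),\\
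q_r(x,w)&:=r^{-m}\int\varphi''\Big(\frac{\|z-x\|}r\Big)\big(u(z-x)\cdot w\big)^2d\mu(z).
\end{align*}
All terms are non-negative, and $S_j$ and $H_r$ may a priori be infinite. The three quantities are unchanged when $\mu$, $x$ and $r$ are rescaled together.

\begin{lemma}\label{lem:pointwise}
For $\mu$-almost every $x\in E$ there is a function $\eps_x(r)$, Borel in $x$ and tending to $0$ as $r\to0$, such that
\begin{equation}\label{eq:pointwise}
(1-\eps_x(r))\,H_r(x,w)\le q_r(x,w)+\eps_x(r)\|w\|^2
\end{equation}
for all $w\in D(x)$ and all $r\le r_0$ with $\eps_x(r)<1$.
\end{lemma}

\begin{proof}
We first remove the linear term from \eqref{eq:taylor}. It cannot simply be dropped, since the curvature of $E$ may make it of order $\|h\|^2$ or larger.

The vectors $\Phi_r:=(F_r|_E,b_r(x))$ lie in the finite-dimensional space $\mathcal F\times\R^n$ and have size $O(r^{m-1})$. Choose radii $\rho_1,\dots,\rho_d$ such that the $\Phi_{\rho_i}$ form a basis of their span. Then
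\[
\Phi_r=\sum_ic_i(r)\Phi_{\rho_i},\qquad|c_i(r)|\le C_xr^{m-1}.
\]
Since $\Phi_r$ is continuous in $r$, we can use the first suitable tuple of rational radii in a fixed enumeration. This makes the constants $C_x$ Borel in $x$.

For $x+h\in E$, the number $F_r(x+h)-F_r(x)-b_r(x)\cdot h$ is a linear function of $\Phi_r$. Hence \eqref{eq:taylor} gives
\[
P_r-Q_r=\sum_ic_i(r)(P_{\rho_i}-Q_{\rho_i})+O(\|h\|^3),
\]
and therefore
\begin{equation}\label{eq:normal}
P_r(x,h)\le Q_r(x,h)+C_xr^{m-1}\Big(\|h\|^2+\int\Delta(z-x,h)\,d\mu(z)\Big)+O(\|h\|^3).
\end{equation}

We now absorb the last integral into the left-hand side, treating separately the terms of \eqref{eq:split}. Since $m\ge1$, the integral $\int\|z-x\|^{-1/2}d\mu(z)$ is bounded. Splitting the domain at $B(x,r/2)$, we get
\[
\int\Delta_N(z-x,h)\,d\mu(z)\le\tfrac43\,rP_r(x,h)+Cr^{-1/2}\|h\|^2.
\]
The terms with $j\notin J$ vanish. For $j\in J$, fixed $r$ and small $h$, Lemma \ref{lem:slices}(ii) gives
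\[
\int\beta(\ell_j(z-x),\ell_j(h))\,d\mu(z)\le\frac{2r\,P_r(x,h)}{\sigma^j_x(B(x,r/2))}.
\]
With a larger $C_x$, set
\[
\eps_x(r):=C_x\Big(r^{1/2}+\sum_{j\in J}\frac{r^m}{\sigma^j_x(B(x,r/2))}\Big).
\]
This tends to zero by Lemma \ref{lem:slices}(iii), and \eqref{eq:normal} becomes
\begin{equation}\label{eq:absorbed}
(1-\eps_x(r))P_r(x,h)\le Q_r(x,h)+\tfrac12\eps_x(r)r^{m-2}\|h\|^2+O(\|h\|^3).
\end{equation}

Keep $r$ fixed, and take $x+h_k\in E$ and $s_k\downarrow0$ with $h_k/s_k\to w$. Fatou's lemma for the term $\Delta_N$, together with Lemma \ref{lem:slices}(i) and (ii) for the other terms, gives
\[
\liminf_k\,2r^{2-m}s_k^{-2}P_r(x,h_k)\ge H_r(x,w).
\]
By \eqref{eq:dichotomy}, $\Delta(z-x,h_k)/s_k\to0$ for $\mu$-almost every $z$. Dominated convergence then gives $2r^{2-m}s_k^{-2}Q_r(x,h_k)\to q_r(x,w)$. Thus \eqref{eq:absorbed} implies \eqref{eq:pointwise}.
\end{proof}

\subsection{Passing to flat tangents}
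In the next statement $w$ need not belong to $V$. It may be a direction that occurs only at scales much smaller than those producing $\lambda$.

\begin{proposition}\label{prop:flat}
For $\mu$-almost every $x_0\in E$ the following holds. Let $\lambda\in\Tan(\mu,x_0)$ be flat, with support $V$, and let $w\in D(x_0)$.
\begin{itemize}
\item[(i)] If $\ell_j(w)\ne0$, then $\ell_j$ does not vanish identically on $V$.
\item[(ii)] If $m\ge2$, then the function $f(s):=\int\varphi(\|v-sw\|)\,d\lambda(v)$ satisfies $f(s)\ge f(0)-o(s^2)$ as $s\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
We take $x_0$ satisfying Lemma \ref{lem:cone}. We also require it to be a density point of each of the sets
\[
\{x\in E:\eps_x(r)\le1/k\text{ for all }r\le1/l\},\qquad k,l\in\mathbb N,
\]
that contains it. Let $\mu_i=\mu_{x_0,r_i}\rightharpoonup\lambda$ and $J':=\{j:\ell_j(w)\ne0\}\subseteq J$. In this proof the slices and the quantities $S_j$, $H_\rho$, $q_\rho$ refer to $\mu_i$.

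By Lemma \ref{lem:cone}(iii), Lemma \ref{lem:pointwise} and a diagonal argument, there are $\eta_i\to0$ and Borel sets $G_i\subseteq(E-x_0)/r_i$ with two properties. First, $\mu_i(B(0,R)\setminus G_i)\to0$ for every $R$. Second, for every $x\in G_i$ there is $w_x\in B(w,\eta_i)$ with
\begin{equation}\label{eq:rescaled}
(1-\eta_i)H_\rho(x,w_x)\le q_\rho(x,w_x)+\eta_i\|w_x\|^2\qquad(0<\rho\le1/\eta_i).
\end{equation}
The right-hand side is bounded, by \eqref{eq:regular}. So, for large $i$,
\begin{equation}\label{eq:Sbound}
S_j(x,\rho)\le C\qquad(j\in J',\ x\in G_i,\ 0<\rho\le1/\eta_i).
\end{equation}
In particular these slices are finite, and \eqref{eq:coarea} applies to $G:=G_i\cap B(0,R)$. Writing $\tau_t$ for the slice on $\{\ell_j=t\}$, we obtain for $j\in J'$
\begin{equation}\label{eq:pairs}
\int\!\!\iint_{G\times G}\rho^{1-m}\psi\Big(\frac{\|z-x\|}\rho\Big)d\tau_t(z)\,d\tau_t(x)\,dt\le\int_GS_j(x,\rho)\,d\mu_i(x)\le C\mu_i(G).
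\end{equation}
By Lemma \ref{lem:cone}(i), for fixed $R$ the set $G$ is within distance $o(1)$ of $V$.

\medskip
\textit{Step 1. Proof of (i).} Taking $R=1$ and $\rho=4$ in \eqref{eq:pairs} gives $\int\tau_t(G)^2dt\le C$. Suppose that $\ell_j$ vanishes on $V$. Then $\ell_j(G)$ lies in an interval of length $o(1)$, and the Cauchy--Schwarz inequality gives $\mu_i(G)=\int\tau_t(G)\,dt\to0$. This contradicts $\mu_i(G)\to\lambda(B(0,1))>0$.

\medskip
\textit{Step 2. A lower bound for the slices.} From now on $m\ge2$. For $j\in J'$, part (i) allows us to choose a linear map
\[
\Pi_j=(\ell_j,\pi_j):\R^n\to\R\times\R^{m-1}
\]
that is an isomorphism on $V$ and sends $\lambda$ to Lebesgue measure. For $y\in\R^{m-1}$ set $|y|_j:=\|(\Pi_j|_V)^{-1}(0,y)\|$, and put
\[
k_j:=\int_{\R^{m-1}}\psi(|y|_j)\,dy.
\]
This is the value of $S_j$ for the measure $\lambda$. Since $G$ is close to $V$,
\begin{equation}\label{eq:lift}
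\|z-x\|=|\pi_j(z-x)|_j+o(1)\qquad\text{for $x,z\in G$ with $\ell_j(x)=\ell_j(z)$.}
\end{equation}

Fix large integers $M,K$, and then $R\gg M^K$. Below, $C$ does not depend on $M,K,R$, and $i$ is large in terms of them. We claim that for each such $i$ there is $a\in\{0,\dots,K-1\}$ such that, with $\rho=M^{a+1/2}$,
\begin{equation}\label{eq:claim}
\frac1{\mu_i(G)}\int_GS_j(x,\rho)\,d\mu_i(x)\ge k_j-C\Big(M^{-1/2}+K^{-1/2}+\frac{M^K}R\Big)\qquad\text{for all }j\in J'.
\end{equation}

For $0\le a\le K$, tile $\R^{m-1}$ by the grid of cubes of side $M^a$. Define
\[
\theta_{j,a}(t,y):=\frac{\tau_t(G\cap\pi_j^{-1}Q)}{|Q|},
\]
where $Q$ is the cube containing $y$. We regard $\theta_{j,a}$ as an element of $L^2(\R^m)$. By \eqref{eq:lift}, and by \eqref{eq:pairs} with $\rho$ a large constant, $\|\theta_{j,0}\|_2^2\le C\mu_i(G)$.

The function $\theta_{j,a+1}$ is obtained by averaging $\theta_{j,a}$ over the larger cubes, so
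\[
\|\theta_{j,a}-\theta_{j,a+1}\|_2^2=\|\theta_{j,a}\|_2^2-\|\theta_{j,a+1}\|_2^2.
\]
Summing over $a$ and $j$, we find one index $a<K$ such that
\begin{equation}\label{eq:increment}
\|\theta_{j,a}-\theta_{j,a+1}\|_2^2\le C\mu_i(G)/K\qquad\text{for all }j\in J'.
\end{equation}

With $\rho=M^{a+1/2}$ and a suitable constant $C_1$, put
\[
g(y):=\rho^{1-m}\psi\big(|y|_j/\rho+C_1M^{-1/2}\big).
\]
Then $\int g=k_j-O(M^{-1/2})$. Let $x,z\in G$ be on the same level of $\ell_j$, and let $y,y'$ lie in the cubes of side $M^a$ that contain $\pi_jx$ and $\pi_jz$. By \eqref{eq:lift} and the monotonicity of $\psi$,
\[
\rho^{1-m}\psi(\|z-x\|/\rho)\ge g(y'-y).
\]
Let $*$ denote convolution in $y$. From \eqref{eq:pairs}, \eqref{eq:increment} and Young's inequality,
\[
\int_GS_j(x,\rho)\,d\mu_i\ge\langle g*\theta_{j,a},\theta_{j,a}\rangle\ge\langle g*\theta_{j,a+1},\theta_{j,a+1}\rangle-CK^{-1/2}\mu_i(G).
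\]
The function $\theta_{j,a+1}(t,\cdot)$ is non-negative and constant on cubes of side $M^{1/2}\rho$, while the support of $g$ has diameter at most $C\rho$. Keeping only pairs of points in the same cube, we get
\[
\langle g*\theta_{j,a+1},\theta_{j,a+1}\rangle\ge(k_j-CM^{-1/2})\,\|\theta_{j,a+1}\|_2^2.
\]
Finally, apply the Cauchy--Schwarz inequality on each cube $U$ of the grid of side $M^K$ in $\R^m$:
\[
\|\theta_{j,a+1}\|_2^2\ge\sum_U\frac{\mu_i(G\cap\Pi_j^{-1}U)^2}{|U|}\ge\Big(1-\frac{CM^K}R\Big)\mu_i(G).
\]
The last inequality holds for large $i$, because $\mu_i(G\cap\Pi_j^{-1}U)\to|U|$ whenever $U$ is contained in $\Pi_j(V\cap B(0,R))$. This proves \eqref{eq:claim}.

\medskip
\textit{Step 3. Proof of (ii).} By (i), the bounded function $u(\cdot)\cdot w$ is continuous at $\lambda$-almost every point. Also, $\lambda$ is invariant under rescaling and under translations by $V$. Hence, uniformly for $x\in G$ and for $\rho$ in a fixed finite set,
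\[
q_\rho(x,w_x)\to\int\varphi''(\|v\|)(u(v)\cdot w)^2d\lambda(v).
\]
The first integral in $H_\rho(x,w_x)$ is lower semicontinuous in the same limit, since $\nabla^2N$ is non-negative and continuous away from $0$.

Average \eqref{eq:rescaled} over $G$, and use \eqref{eq:Sbound} and \eqref{eq:claim}. Letting $i\to\infty$, then $R\to\infty$, and then $M,K\to\infty$, we arrive at
\begin{equation}\label{eq:flatineq}
\int\psi(\|v\|)\nabla^2N(v)[w,w]\,d\lambda+2\sum_{j\in J'}\ell_j(w)^2k_j\le\int\varphi''(\|v\|)(u(v)\cdot w)^2d\lambda.
\end{equation}

Now apply \eqref{eq:taylor} to the measure $\lambda$, with $x=0$, $r=1$ and $h=sw$. The barycenter vanishes because $u$ is odd. The quantity $2Q_1/s^2$ tends to the right-hand side of \eqref{eq:flatineq}, and $2P_1/s^2$ tends to the left-hand side. For the terms $\beta$ this follows from \eqref{eq:beta}. For $\Delta_N$ it follows from dominated convergence, since $1/\|v\|$ is locally $\lambda$-integrable when $m\ge2$. This proves (ii).
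\end{proof}

\subsection{Equality in Brunn's theorem}

\begin{proposition}\label{prop:cyl}
Let $m\ge2$. For $\mu$-almost every $x_0\in E$, the support $V$ of every flat measure $\lambda\in\Tan(\mu,x_0)$ is cylindrical in $W(x_0)$.
\end{proposition}

\begin{proof}
Condition \eqref{eq:cyl} is linear in $(w,\bar w)$, so we may take $w\in D(x_0)$. By Proposition \ref{prop:flat}(i), every $\ell_j$ that vanishes on $V$ also vanishes at $w$. Therefore the restriction of the norm to $V+\R w$ is differentiable at almost every point of $V$.

Consider the sections
\[
K_s:=\{v\in V:\|v-sw\|\le1\},\qquad A(s):=\lambda(K_s).
\]
We have $K_{-s}=-K_s$ and $\frac12(K_s+K_{-s})\subseteq K_0$. By Brunn's concavity theorem, the even function $A$ is non-increasing on $[0,\infty)$. Since $f(s)=\int_0^1\psi(t)t^mA(s/t)\,dt$, Proposition \ref{prop:flat}(ii) gives
\[
0\le A(0)-A(s)\le C(f(0)-f(s))=o(s^2).
\]

By Theorem \ref{thm:FMP} there are $w_s\in V$ with $\lambda(K_s\triangle(K_{-s}+2sw_s))=o(s)$. The vectors $w_s$ are bounded, because $\lambda(K_{\pm s}\triangle K_0)=O(s)$. Take a sequence $s\downarrow0$ along which $w_s\to\bar w$, and put $w':=w-\bar w$. Along this sequence the two bodies
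\[
K_{\pm s}\mp s\bar w=\{v\in V:\|v\mp sw'\|\le1\}
\]
have a symmetric difference of measure $o(s)$.

For almost every unit vector $v\in V$, their radial functions in the direction $v$ are $1\pm s\,\partial_{w'}\|v\|+o(s)$. Polar coordinates and Fatou's lemma give $\partial_{w'}\|v\|=0$ for almost every $v\in V$. At such a point, every subgradient $\xi$ satisfies $\xi\cdot w'=0$. This is \eqref{eq:cyl}.
\end{proof}

\section{Monotonicity and rigidity}\label{sec:mono}

We now pass from the flat tangent measures to all of them.

\begin{proposition}\label{prop:rigid}
For $\mu$-almost every $x_0\in E$ and every $\nu\in\Tan(\mu,x_0)$, the metric space $(\supp\nu,\norm)$ is isometric to an $m$-dimensional normed space.
\end{proposition}

\begin{proof}
Put $W=W(x_0)$. Let $T$ and $V(z)$ be given by Propositions \ref{prop:balanced} and \ref{prop:stress}. By Proposition \ref{prop:tan}(ii), for $\nu$-almost every $z$ the plane $V(z)$ supports a flat tangent measure of $\mu$ at $x_0$. This has two consequences.

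First, $\|T(z)\|\le1$ almost everywhere. For $m=1$ this is part of Proposition \ref{prop:stress}(ii). For $m\ge2$ it follows from Propositions \ref{prop:cyl} and \ref{prop:stress}(iii).

Second, if $\ell_j$ does not vanish identically on $W$, then its level sets are $\nu$-null. Otherwise a density point $z$ of a level set would have $V(z)\subseteq\ker\ell_j$, against Proposition \ref{prop:flat}(i). So, for every $x\in\supp\nu$ and $\nu$-almost every $z$, the restriction of the norm to $W$ is of class $C^1$ near $z-x$.

Fix $x\in\supp\nu$ and $r>0$. Mollifying in $W$, we may therefore apply Proposition \ref{prop:stress}(i) to the components of $\varphi(\|z-x\|/r)(z-x)$. For $w\in W$ this gives
\begin{equation}\label{eq:mono}
\int\varphi\Big(\frac{\|z-x\|}r\Big)T(z)w\,d\nu(z)=\int\psi\Big(\frac{\|z-x\|}r\Big)\big(u(z-x)\cdot T(z)w\big)\frac{z-x}r\,d\nu(z).
\end{equation}
Take the trace and compare with \eqref{eq:radial}:
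\[
\int\psi\Big(\frac{\|z-x\|}r\Big)\Big(\|z-x\|-u(z-x)\cdot T(z)(z-x)\Big)d\nu(z)=0.
\]
Since $\|T\|\le1$, the expression in parentheses is non-negative. As $r$ is arbitrary, it vanishes for almost every $z$.

Thus the linear form $w\mapsto u(z-x)\cdot T(z)w$ on $W$ has norm at most one and takes the value $\|z-x\|$ at $z-x$. By differentiability, only one form has these properties. Exchanging the roles of $x$ and $z$ as well, we conclude that for $\nu\times\nu$-almost every $(x,z)$,
\begin{equation}\label{eq:labels}
u(z-x)\cdot T(z)w=u(z-x)\cdot w=u(z-x)\cdot T(x)w\qquad\text{for all }w\in W.
\end{equation}

We show next that the kernel of $T$ is constant. Consider the averages
\[
\bar T_{x,r}:=\frac1{c\,r^m}\int\varphi\Big(\frac{\|z-x\|}r\Big)T(z)\,d\nu(z).
\]
They have trace $m$ and norm at most one, and $\bar T_{x,r}-\bar T_{0,r}\to0$ as $r\to\infty$. By \eqref{eq:mono} and \eqref{eq:labels}, for almost every $x$ the map $\bar T_{x,r}$ vanishes on $\ker T(x)$ for all $r$.

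Let $\bar T$ be a limit point of $\bar T_{0,r}$ as $r\to\infty$, and put $Z:=\ker\bar T$. Then $\ker T(x)\subseteq Z$ for almost every $x$. The eigenvalues of $\bar T$ have modulus at most one and sum to $m$, so $\bar T$ has rank at least $m$. Since $T(x)$ has rank $m$, it follows that $\ker T(x)=Z$ almost everywhere and that $\dim(W/Z)=m$.

By \eqref{eq:labels}, $u(z-x)$ annihilates $Z$ for almost every pair $(x,z)$. Hence the class of $z-x$ in $W/Z$ has quotient norm $\|z-x\|$. By continuity, the quotient map is an isometry of $\supp\nu$ onto a closed set $Y\subseteq W/Z$.

The image of $\nu$ is an $m$-uniform measure in the $m$-dimensional space $W/Z$. By differentiation, it is the restriction to $Y$ of the Haar measure that gives mass $\Theta$ to the unit ball. Uniformity then says that $Y$ has full measure in every ball centered at $0$. Being closed, $Y$ is all of $W/Z$.
\end{proof}

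\section{Proof of the main theorems}\label{sec:proof}

\begin{itemize}
\item[(i)] \textbf{Integrality.} Let the norm be arbitrary, and let $\mu\ne0$ have $\alpha$-density. Take a point $x$ at which Proposition \ref{prop:tan} holds, and a measure $\nu\in\Tan(\mu,x)$. Since $\nu$ is uniform, $\supp\nu\cap B(0,1)$ is a regular piece for $\nu$. By Proposition \ref{prop:balanced}, $\nu$ has a balanced tangent measure $\nu'$ at some point of its support. By Proposition \ref{prop:stress}, $\alpha$ is an integer $m$ and $\nu'$ has a flat tangent measure. Using Proposition \ref{prop:tan}(ii) twice, we see that this flat measure belongs to $\Tan(\mu,x)$. This proves Theorem \ref{thm:marstrand}.

\item[(ii)] \textbf{Reduction to one piece.} Now let the norm be admissible and let $\mu$ have finite rank. Cover almost all of $\R^n$ by countably many regular pieces, and for each of them restrict $\mu$ to a large ball. Each $(\ell_j)_\#\mu$ then has only countably many atoms. Subdividing and using inner regularity, we may assume that every piece $E$ satisfies \eqref{eq:dichotomy}. By \eqref{eq:regular} and \cite[Theorem 6.9]{Mat}, the measures $\mu\res E$ and $\HH^m\res E$ are comparable. It remains to show that $E$ is $m$-rectifiable.

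\item[(iii)] \textbf{Rectifiability.} At almost every $x\in E$ the set $E$ has positive lower density, and the tangent measures of $\HH^m\res E$ are multiples of those of $\mu$. By Proposition \ref{prop:rigid} their supports are isometric to $m$-dimensional normed spaces. By John's theorem they are therefore bi-Lipschitz homeomorphic to $\R^m$, with a constant depending only on $m$ and $\norm$. Theorem \ref{thm:bate} shows that $E$ is $m$-rectifiable, and Theorem \ref{thm:main} is proved.\qed
\end{itemize}

\end{document}
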